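\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amscd,amsmath}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\colim}{colim}
\newcommand{\cc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{constr}[thm]{Construction}

\begin{document}

\title{The stable Atiyah--Jones theorem in motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Framed instantons on $S^4$ were identified by Atiyah and Donaldson with framed algebraic bundles on $\bb P^1\times\bb P^1$. By a theorem of Taubes, their moduli spaces converge to a fourfold loop space as the charge grows. The purpose of this paper is to prove the motivic form of that theorem. Let $G$ be a split simply connected almost simple group of rank at least two over a field, whose characteristic is not 2 if $G$ is symplectic. We show that the moduli space of framed $G$-bundles, stabilized by one explicit gluing map, is motivically equivalent to $\Omega^2_{\bb P^1}BG$. Moreover, its singular construction computes the sections of this loop space on every smooth affine scheme.
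\end{abstract}

\keywords{Motivic homotopy theory, framed bundles, loop spaces}
\subjclass[2020]{14F42, 14D21, 20G35}

\maketitle
\tableofcontents

\section{Introduction}

The problem raised by Atiyah and Jones in~\cite{AJ} is to compare the moduli spaces of framed instantons on $S^4$ with the fourfold loop space of the classifying space of the structure group. The comparison in the limit of large charge is due to Taubes~\cite{Ta} (see also Gravesen~\cite{Gr}). Stability ranges were then obtained for classical groups in~\cite{BHMM,Ki,Ti}. By Atiyah~\cite{At} and Donaldson~\cite{Do} the moduli spaces are algebraic varieties, so the problem makes sense in the motivic homotopy category~\cite{MV} over any field. There it asks for a geometric model of the double $\bb P^1$-loop space of $BG$. The single loop space was determined by Bachmann~\cite{Ba}: it is the affine Grassmannian. In this paper we determine the double loop space.

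Let $k$ be a field and let $G$ be a split simply connected almost simple $k$-group. Let $x,y$ be the coordinates on $\bb P^1\times\bb P^1$. For a smooth $k$-algebra $A$, denote by $M(A)$ the set of isomorphism classes of \emph{framed bundles}, that is, of $G$-torsors on $\bb P^1\times\bb P^1\times\Spec A$ with a trivialization along $\{x=\infty\}\cup\{y=\infty\}$. Over $\bb C$ the presheaf $M$ is represented by the disjoint union of the smooth varieties $M_n$ of framed instantons of charge $n\geq0$ (see~\cite{BFG}). Let $\mathbf B$ be the motivic localization of $BG$. Framed bundles are Nisnevich locally trivial and have no automorphisms (Lemma~\ref{orbits}), so they have a classifying map
$$\iota:M\to\mathbf Z:=\Omega^2_{\bb P^1}\mathbf B.$$

Over $\{x\neq\infty\}$ a framed bundle is given by a transition function in $G(A[x,y^{\pm1}])$. The \emph{gluing map} $\sigma:M\to M$ multiplies a suitably normalized transition function on the left by the element
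$$\mat{x^e}{-y}{y^{-1}}{0}$$
of the subgroup $SL_2$ of a long root (see Construction~\ref{sigma}). Here $e=2$ if $G$ is symplectic and $e=1$ otherwise. Set $M[\sigma^{-1}]=\colim(M\xrightarrow{\sigma}M\xrightarrow{\sigma}\cdots)$. As usual, $\Sing F(R)=F(R[\Delta^\bullet])$ is the singular construction on a presheaf $F$.

\begin{thm}[Main]\label{main}
Suppose that $G$ has rank at least two, and that $\operatorname{char}k\neq2$ if $G$ is symplectic. Then $\iota\sigma$ is homotopic to $\tau\iota$ for a translation $\tau$ of the loop space $\mathbf Z$, and the induced map
$$\Sing M[\sigma^{-1}](R)\to\mathbf Z(R)$$
is a weak equivalence for every smooth $k$-algebra $R$. In particular, $M[\sigma^{-1}]$ is motivically equivalent to $\Omega^2_{\bb P^1}\mathbf B$.
\end{thm}

Thus every motivic family of framed bundles over a smooth affine base becomes algebraic once enough instantons are glued in, and the same is true of homotopies between families. As an application we show in Section~\ref{appl} that complex realization commutes with $\Omega^2_{\bb P^1}$ on $BSL_r$ for $r\geq3$. Theorem~\ref{main} is a stable statement, like that of Taubes. We prove no stability range, and our method does not apply to $G=SL_2$.

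In the limit of infinite rank the comparison is a form of Bott periodicity; see~\cite{Ki,Sa,Ti}, and~\cite{BV} for algebraic versions of periodicity by spaces of rational curves. For spaces of rational curves in a variety the topological comparison goes back to Segal~\cite{Se}, and Beraldo~\cite{Be} has proved a stable version for rationally connected varieties. On the motivic side, Cazanave~\cite{Ca} compared rational functions with $\pi_0\Omega_{\bb P^1}\bb P^1$.

Our proof uses Cazanave's monoid, the affine representability theorems of Asok, Hoyois and Wendt~\cite{AHW1,AHW3}, and a theorem of Stavrova~\cite{Sta}. As in~\cite[Sections 4, 5]{GP}, homotopies are written down by means of monic polynomials of large degree. The main step is Proposition~\ref{approx}. It uses the Chevalley commutator formula to replace a root element with monic denominators by a polynomial one, at the price of gluing in a constant bundle.

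In the rest of the paper \emph{$G$ and $k$ are as in Theorem~\ref{main}}.

\section{Three theorems}

In this section we state three theorems on gluing maps and deduce Theorem~\ref{main} from them. Presheaves are defined on smooth affine $k$-schemes. A map of presheaves is called an \emph{equivalence} if it becomes a sectionwise weak equivalence after applying $\Sing$. Two maps are called \emph{homotopic}, written $\simeq$, if they become homotopic after applying $\Sing$.

\begin{notn}
Set $t=x^{-1}$ and $s=y^{-1}$. For a commutative $k$-algebra $A$ set
$$O_A=(1+tA[t])^{-1}A[t],\qquad \Lambda_A=O_A[t^{-1}].$$
Thus $\Lambda_A$ is the localization of $A[x]$ at all monic polynomials, $\Lambda_k=k(x)$, and $t$ lies in the Jacobson radical of $O_A$. There is a decomposition of $A$-modules
\begin{equation}\label{split}
\Lambda_A=A[x]\oplus tO_A.
\end{equation}
For a $k$-algebra $B$ set
$$\cc G(B)=G(B[y^{\pm1}]),\qquad \cc P(B)=G(B[y]),\qquad \cc P^-(B)=G(B[s]).$$
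For $r\geq1$ let $\cc K^r_A$ be the kernel of $\cc G(O_A)\to\cc G(O_A/t^r)$. We write $x_\beta(a)$ for the root elements of $G$ and fix a long root $\alpha_0$. Matrices of size two are regarded as elements of $G$ through the subgroup $SL_2$ of $\alpha_0$.
\end{notn}

\begin{defs}
Let $D$ be $k$ or $k[\nu]$. A \emph{gluing datum} over $D$ is an element $\eps\in\cc K^1_D$ together with a factorization
$$\eps=\gamma_\eps h_\eps,\qquad \gamma_\eps\in\cc G(D[x]),\quad h_\eps\in\cc P^-(\Lambda_D).$$
A \emph{pointed rational function} over $D$ is a fraction $f=Q/P$, where $P,Q\in D[x]$ generate the unit ideal, $P$ is monic and $\deg Q<\deg P$.
\end{defs}

For such an $f$ write $PU+QV=1$ with $\deg V<\deg P$. For every $m\geq1$ one has
\begin{equation}\label{factor}
x_{\alpha_0}(fy^m)=\mat{1}{fy^m}{0}{1}=\mat{U}{Qy^m}{-Vs^m}{P}\mat{P}{0}{Vs^m}{P^{-1}},
\end{equation}
and this is a gluing datum.

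\begin{thm}[Gluing]\label{gluing}
A gluing datum $\eps$ over $k$ determines a map $\sigma_\eps:M\to M$ and a translation $\tau_\eps$ of $\mathbf Z$ by a point of $\mathbf Z(k)$ such that $\iota\sigma_\eps\simeq\tau_\eps\iota$.
\end{thm}

We write $\sigma_f$, $\tau_f$, $\gamma_f$, $h_f$ for the objects attached to the datum~\eqref{factor} with $m=1$. By definition, $\sigma=\sigma_{t^e}$ and $\tau=\tau_{t^e}$. A gluing datum $\eps$ over $k$ is called \emph{admissible} if $\sigma_\eps\simeq\sigma_f$ for some pointed rational function $f$ over $k$.

\begin{thm}[Cofinality]\label{cofinal}
For any admissible $\eps_1,\dots,\eps_l$ there are a pointed rational function $g$ over $k$ and an integer $n\geq0$ such that $\sigma_g\sigma_{\eps_l}\cdots\sigma_{\eps_1}\simeq\sigma^n$.
\end{thm}

\begin{thm}[Lifting]\label{lifting}
Let $R$ be a smooth $k$-algebra and let $(K,L)$ be a pair of finite simplicial complexes. Let $a:L\to\Sing M(R)$ and $b:K\to\mathbf Z(R)$ be maps of spaces with $b|_L\simeq\iota a$. Then there are admissible $\eps_1,\dots,\eps_l$ and a map of spaces $a':K\to\Sing M(R)$ such that
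$$a'|_L\simeq\sigma_{\eps_l}\cdots\sigma_{\eps_1}a\quad\text{and}\quad \iota a'\simeq\tau_{\eps_l}\cdots\tau_{\eps_1}b.$$
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{gluing} the maps $\tau^{-n}\iota$ assemble to a map $\iota_\infty:\Sing M[\sigma^{-1}]\to\mathbf Z$. Up to homotopy, a translation of $\mathbf Z$ is determined by its effect on the class of the trivial framed bundle. Hence the homotopy of Theorem~\ref{cofinal} implies that $\tau_g\tau_{\eps_l}\cdots\tau_{\eps_1}\simeq\tau^n$. Replacing $a'$ by $\sigma_ga'$, we may therefore write the conclusion of Theorem~\ref{lifting} as
$$a'|_L\simeq\sigma^na\quad\text{and}\quad\iota a'\simeq\tau^nb.$$
A sphere in $\Sing M[\sigma^{-1}](R)$ comes from a finite stage. So the pairs $(K,L)=(D^{i+1},S^i)$, $i\geq0$, show that $\iota_\infty$ is injective on $\pi_0$ and on all homotopy groups. The pairs $(S^i,\emptyset)$ show that it is surjective on $\pi_0$ and on free homotopy classes of spheres. Since $\mathbf Z(R)$ is a loop space, its fundamental groups act trivially on its homotopy groups. Thus $\iota_\infty$ is surjective on all homotopy groups as well.
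\end{proof}

\section{Notation and known results}

We extend $\mathbf B$ to essentially smooth $k$-schemes by filtered colimits. For an ideal $I$ of a ring $B$, let $E(I)\subset G(B)$ be the subgroup generated by the $x_\beta(a)$ with $a\in I$, and let $E(B,I)$ be its normal closure in $E(B)$. Elements of $E(B)$ are called elementary. We shall use the following results.

\begin{itemize}
\item[(F1)] A generically trivial $G$-torsor on a smooth $k$-scheme is Nisnevich locally trivial~\cite{Ni}. If $A$ is a smooth $k$-algebra, then Nisnevich locally trivial $G$-torsors over polynomial rings over $A$ are extended from $A$, and $\mathbf B(A)\simeq\Sing B_{\mathrm{Nis}}G(A)$ \cite[Theorems 2.4, 2.5]{AHW3}. In particular, the base component of $\mathbf B(A)$ is the classifying space of $G(A[\Delta^\bullet])$. The last assertion passes to localizations of $A$.
\item[(F2)] If $B$ is a regular $k$-algebra, then $G(B[\lambda])=G(B)E(B[\lambda])$ \cite[Theorem 1.3]{Sta} (applied over the prime field). Hence $\pi_1\mathbf B(B)=G(B)/E(B)$ when $B$ is a localization of a smooth $k$-algebra.
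\item[(F3)] There is an integer $c\geq1$ such that $E(B,\lambda^cB)\subset E(\lambda B)$ for all commutative rings $B$ and all $\lambda\in B$. This goes back to Tits and Vaserstein; see~\cite[Section 3]{Ste}.
\item[(F4)] Suppose that a square of simplicial spaces is levelwise homotopy Cartesian, and that both terms of its right column have constant levelwise $\pi_0$. Then its realization is homotopy Cartesian \cite[Lemma 4.2.2]{AHW1}.
\end{itemize}

Since $G$ is simply connected, the points of its open Bruhat cell over any ring are elementary, and so are all its points over a Euclidean ring. By (F2), the groups $\cc G(k[x])$, $\cc P^-(k[x])$ and $\cc P^-(k(x))$ consist of elementary elements. Multiplying the parameters of the root elements by a variable $\nu$, we join any element of these groups to $1$ by a path which is polynomial in $\nu$.

\begin{notn}
Fix a closed embedding of $G$ in a special linear group. Entries of elements of $G$ refer to this embedding. For $j\geq1$ let $\cc U_j(B)$ be the kernel of $G(B[s])\to G(B[s]/s^j)$, and set $\cc U=\cc U_1$. The substitution $s\mapsto\nu s$ contracts the presheaves $A\mapsto\cc U_j(A[x])$ and $A\mapsto\cc U(\Lambda_A)$.

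Let $Y(B)=\cc G(B)/\cc P(B)$ be the set of cosets, with base point $o$. The map $u\mapsto uo$ identifies $\cc U(B)$ with the \emph{big cell} $\cc U(B)o$, which is stable under $\cc P^-(B)$. Note that $Y(A[x])\subset Y(\Lambda_A)$. For $g\in\cc G(\Lambda_A)$ set
$$N^g(A)=Y(A[x])\cap g\,\cc U(\Lambda_A)o,\qquad N=N^1.$$
\end{notn}

\begin{lem}\label{open}
Let $A$ be a commutative $k$-algebra.
\begin{itemize}
\item[(1)] A $G$-torsor on $\bb P^1_{O_A}$ which is trivial modulo $t$ is pulled back from $O_A$.
\item[(2)] Each $\kappa\in\cc K^1_A$ is a product $\kappa_-\kappa_+$ with $\kappa_-\in\cc U(O_A)\cap\cc K^1_A$ and $\kappa_+\in\cc P(O_A)\cap\cc K^1_A$.
\item[(3)] If $\phi\in N^g(A)$, then there is an $r$ such that $\phi\in N^{\kappa g}(A')$ for every $A$-algebra $A'$ and every $\kappa\in\cc K^r_{A'}$.
\end{itemize}
\end{lem}

\begin{proof}
The trivial torsor on $\bb P^1$ has automorphism group $G$, and $H^1(\bb P^1,\cc O)=0$. So $BG$ is an open substack of the stack of $G$-torsors on $\bb P^1$. An open subset of $\Spec O_A$ containing $\{t=0\}$ is the whole spectrum, whence (1). Applying (1) to the torsor with transition function $\kappa$, we get $\kappa\in\cc U(O_A)\cc P(O_A)$. Both factors are trivial modulo $t$, because $\cc U\cap\cc P=1$. This proves (2).

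For (3), write $\phi=guo$ with $u\in\cc U(\Lambda_A)$. The entries of $(gu)^{\pm1}$ have poles of finite order in $t$. So for large $r$ the element $\kappa'=(gu)^{-1}\kappa^{-1}gu$ lies in $\cc K^1_{A'}$. By (2), $\kappa^{-1}\phi=gu\kappa'o\in g\,\cc U(\Lambda_{A'})o$.
\end{proof}

\section{Framed bundles and the big cell}

The set $Y(B)$ classifies torsors on the $y$-line $\bb P^1_B$ which are equipped with a trivialization over $\{y\neq0\}$ and admit one over $\{y\neq\infty\}$. The big cell consists of those which are trivial on $\bb P^1_B$.

\begin{lem}\label{orbits}
Let $A$ be a smooth $k$-algebra. Framed bundles over $A$ are Nisnevich locally trivial and have no non-trivial automorphisms. The group $\cc U(A[x])$ acts freely on $N(A)$, and the set of orbits is naturally identified with $M(A)$.
\end{lem}

\begin{proof}
Let $\cc E$ be a framed bundle. By Lemma~\ref{open}(1), it has a unique trivialization over $\bb P^1_{O_A}$ which extends the framing along $\{y=\infty\}$. This trivialization extends the framing along $\{x=\infty\}$ as well, since maps $\bb P^1_A\to G$ are constant. It follows that $\cc E$ has no automorphisms and is generically trivial. By (F1), it is Nisnevich locally trivial, and its restrictions to $A[x][s]$ and $A[x][y]$ are extended from $A[x]$. The first one therefore has a trivialization extending the framing at $s=0$, unique up to $\cc U(A[x])$. The second one is trivial, because it is trivial at $y=1$. We obtain a $\cc U(A[x])$-orbit in $N(A)$.

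Conversely, a point of $N(A)$ gives a torsor on $\bb P^1_{A[x]}$ trivialized along $\{y=\infty\}$, and this trivialization extends uniquely over $\bb P^1_{\Lambda_A}$. We use the extension to glue with the trivial torsor on $\bb P^1_{O_A}$. This is possible since $\Spec O_A$ is a limit of open neighborhoods of $\{x=\infty\}$. The two constructions are mutually inverse. The action is free because $\cc U(\Lambda_A)$ acts freely on the big cell.
\end{proof}

Write $pr:N\to M$ for the quotient map. Let $\cc Q_j(B)$ be the kernel of $G(B[s]/s^j)\to G(B)$, and let $\cc Q_j(O_A,t)$ be the kernel of $\cc Q_j(O_A)\to\cc Q_j(A)$.

\begin{defs}
Let $N_j(A)$ be the set of those $\phi=uo\in N(A)$ for which the image of $u\in\cc U(\Lambda_A)$ in $\cc Q_j(\Lambda_A)$ lies in $\cc Q_j(O_A,t)$. Thus $N=N_1\supset N_2\supset\cdots$.
\end{defs}

\begin{lem}\label{normal}
\begin{itemize}
\item[(1)] $M(A)$ is the quotient of $N_j(A)$ by the free action of $\cc U_j(A[x])$. Hence $pr:N_j\to M$ is an equivalence.
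\item[(2)] Every $\phi\in N_j(A)$ has the form $u''u'o$ with $u''\in\cc U_j(\Lambda_A)$ and $u'\in\cc K^1_A$.
\item[(3)] Suppose $\eps\in\cc K^1_A$ and the entries of $\eps^{\pm1}$ have degree at most $d$ in $y$. Then $N_j(A)\subset N^\eps(A)$ for $j>2d$.
\end{itemize}
\end{lem}

\begin{proof}
Elements of $\cc Q_j(B)$ lie in the open Bruhat cell, so they are elementary. Hence $\cc U(B)\to\cc Q_j(B)$ is surjective. The group $\cc Q_j(B)$ has a central filtration with quotients $\mathrm{Lie}(G)\otimes B$. By~\eqref{split} and induction on $j$, multiplication is a bijection
$$\cc Q_j(A[x])\times\cc Q_j(O_A,t)\to\cc Q_j(\Lambda_A).$$
So every $\cc U(A[x])$-orbit in $N(A)$ meets $N_j(A)$ in exactly one $\cc U_j(A[x])$-orbit. Thus $\Sing N_j\to\Sing M$ is a principal fibration under a contractible simplicial group, and (1) follows.

Let $\phi=uo\in N_j(A)$. Lift the image of $u$ in $\cc Q_j(O_A,t)$ to $\tilde u\in\cc U(O_A)$ and take $u'=\tilde u\cdot(\tilde u|_{t=0})^{-1}$. This proves (2). Finally,
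$$\eps^{-1}\phi=(\eps^{-1}u''\eps)(\eps^{-1}u')o.$$
The first factor lies in $\cc U(\Lambda_A)$ if $j>2d$, and $(\eps^{-1}u')o$ lies in the big cell by Lemma~\ref{open}(2).
\end{proof}

\section{Elementary paths}

\begin{lem}\label{elem}
Let $A$ be a smooth $k$-algebra. Every $z=z(\lambda)\in\cc G(\Lambda_{A[\lambda]})$ with $z(0)=1$ is elementary.
\end{lem}

\begin{proof}
Set $A'=A[\lambda]$ and $\mathbf C(X)=\mathbf B(X\times\bb G_m)$. By (F2), the group $H(B):=\pi_1\mathbf C(B)$ equals $\cc G(B)/E(B[y^{\pm1}])$ for the rings $B$ below. By Zariski descent, $\mathbf C(\bb P^1_{A'})$ is the homotopy fibre product of $\mathbf C(A'[x])$ and $\mathbf C(O_{A'})$ over $\mathbf C(\Lambda_{A'})$. This gives a natural injection
$$H(A'[x])\backslash H(\Lambda_{A'})/H(O_{A'})\hookrightarrow\pi_0\mathbf C(\bb P^1_{A'}).$$
Evaluation at $\lambda=0$ is bijective on the target. So the double coset of $z$ is trivial.

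We claim that every $\kappa\in\cc K^1_{A'}$ is elementary. Write $\kappa=\kappa_-\kappa_+$ as in Lemma~\ref{open}(2). By (F2), $\kappa_-$ is elementary, and $\kappa_+$ has the same class as $\kappa_+|_{y=0}\in G(O_{A'})$. The latter element is trivial modulo $t$. Hence it lies in the open Bruhat cell, which proves the claim.

Since $\cc G(O_{A'})=\cc G(A')\cc K^1_{A'}$, it follows that $z$ has the same class as some $g\in\cc G(A'[x])$. By (F2) we may take $g\in\cc G(A[x])$. Setting $\lambda=0$ shows that the class of $g$ in $H(\Lambda_A)$ is trivial, whence the lemma.
\end{proof}

Call a root $\beta$ \emph{good} if there is a long root $\alpha\neq\beta$ with $(\alpha,\beta)>0$. Short roots are good, because the long roots span the root space. If $G$ is not symplectic, then every long root lies in a subsystem of type $A_2$, and so all roots are good.

\begin{cor}\label{word}
Under the assumptions of Lemma~\ref{elem} there is an $n\geq1$ such that
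$$z(\lambda^n)=x_{\beta_1}(a_1)\cdots x_{\beta_l}(a_l)$$
with good roots $\beta_i$ and with $a_i\in\lambda\Lambda_{A[\lambda]}[y^{\pm1}]$.
\end{cor}

\begin{proof}
Set $B=\Lambda_{A[\lambda]}[y^{\pm1}]$. The surjection $B\to B/\lambda B$ splits, so an elementary element which is trivial modulo $\lambda$ lies in $E(B,\lambda B)$. By (F3), $z(\lambda^c)\in E(\lambda B)$, and hence $z(\lambda^{2c})\in E(\lambda^2B)$. If $G$ is symplectic, a long root $\beta$ is the sum of two orthogonal short roots $\beta',\beta''$. Then $x_\beta(\lambda^2a)$ is the commutator of $x_{\beta'}(\lambda)$ and $x_{\beta''}(\pm\lambda a/2)$.
\end{proof}

\section{A model for the double loop space}

Define presheaves $X(A)=Y(A[x])$, $Y_\Lambda(A)=Y(\Lambda_A)$, $\cc U_\Lambda(A)=\cc U(\Lambda_A)$ and $\cc G_\Lambda(A)=\cc G(\Lambda_A)$. By definition, $N=X\times_{Y_\Lambda}\cc U_\Lambda$. We now compute the corresponding homotopy fibre product.

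\begin{prop}\label{model}
The homotopy fibre product of $\Sing X\to\Sing Y_\Lambda\leftarrow\Sing\cc U_\Lambda$ is equivalent to $\mathbf Z$, in such a way that the canonical map from $N$ becomes $\iota\circ pr$. Moreover, $\Sing X\to\Sing Y_\Lambda$ is equivalent to a map of presheaves of loop spaces with fibre $\mathbf Z$.
\end{prop}

\begin{proof}
Let $\mathbf Y=\Omega_{\bb P^1}\mathbf B$, where the loops are taken along the $y$-line pointed at $\infty$. Classifying maps give $Y(B)\to\mathbf Y(B)$ for every localization $B$ of a smooth $k$-algebra. As in~\cite[Section 2]{Ba}, they induce a weak equivalence
\begin{equation}\label{single}
Y(B[\Delta^\bullet])\simeq\mathbf Y(B).
\end{equation}
Indeed, by descent and homotopy invariance $\mathbf Y(B)$ is the fibre of $\mathbf B(B[y])\to\mathbf B(B[y^{\pm1}])$. This map is injective on $\pi_0$, as one sees by setting $y=1$. By (F1) its fibre is the quotient of $\cc G(B[\Delta^\bullet])$ by $\cc P(B[\Delta^\bullet])$.

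Set $\mathbf Y'(A)=\fib(\mathbf Y(O_A)\to\mathbf Y(A))$. The description of $pr$ in Lemma~\ref{orbits} gives a map from the first of the following squares to the second:
$$\begin{CD}N(A)@>>>X(A)\\@VVV@VVV\\ \cc U_\Lambda(A)@>>>Y_\Lambda(A)\end{CD}
\qquad\qquad
\begin{CD}\mathbf Z(A)@>>>\mathbf Y(A[x])\\@VVV@VVV\\ \mathbf Y'(A)@>>>\mathbf Y(\Lambda_A).\end{CD}$$
It is $\iota\circ pr$ in the upper left corner and constant in the lower left corner. The required homotopies come from the canonical trivialization of torsors in the big cell.

This map is an equivalence in all corners except the upper left one. Both lower left terms are contractible; for $\mathbf Y'$ use the homomorphism $O_A\to O_{A[\mu]}$, $t\mapsto\mu t$. For the upper right terms use~\eqref{single}. For the lower right terms, the contraction of $\Delta^i$ and the inclusion $\Lambda_A[\nu]\subset\Lambda_{A[\nu]}$ show that $Y(\Lambda_A)\to Y(\Lambda_A[\Delta^i])$ is an $\bb A^1$-homotopy equivalence of presheaves in $A$. Now realize in $i$ and apply~\eqref{single} with $B=\Lambda_A$.

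The second square is homotopy Cartesian by Zariski descent on the $x$-line. The presheaf $\pi_0\mathbf Y(A[x])$ is $\bb A^1$-invariant. So is $\pi_0\mathbf Y(\Lambda_A)$: for $g\in\cc G(\Lambda_{A[\lambda]})$ the element $g\cdot g(0)^{-1}$ is elementary by Lemma~\ref{elem}, so $go$ and $g(0)o$ lie in the same component of~\eqref{single}. By (F4) the second square remains homotopy Cartesian after applying $\Sing$. This proves the first assertion. The second one follows, because $\mathbf Y$ is a loop space.
\end{proof}

\begin{defs}
For $g\in\cc G(\Lambda_A)$ set
$$W^g(A)=\{(\phi,z)\mid z\in\cc G(\Lambda_{A[\lambda]}),\ z(0)=g,\ \phi\in N^{z(1)}(A)\},\qquad W=W^1.$$
We embed $N^g$ in $W^g$ by means of constant paths $z$. For $g=g(\mu)\in\cc G(\Lambda_{k[\mu]})$ let $W^{[g]}(A)$ be the set of triples $(\mu,\phi,z)$ with $\mu\in A$ and $(\phi,z)\in W^{g(\mu)}(A)$.
\end{defs}

\begin{lem}\label{paths}
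The inclusion $N\subset W$ is equivalent to $\iota:M\to\mathbf Z$. For every $g\in\cc G(\Lambda_{k[\mu]})$ the inclusions $W^{g(0)}\subset W^{[g]}\supset W^{g(1)}$ are equivalences. They represent the transport of the homotopy fibre of $\Sing X\to\Sing Y_\Lambda$ along the path $g(\mu)o$.
\end{lem}

\begin{proof}
Let $\Pi(A)$ be the group of all $z\in\cc G(\Lambda_{A[\lambda]})$ with $z(0)=1$. It is contracted by $z(\nu\lambda)$. Evaluation at $\lambda=1$ gives a homomorphism of simplicial groups $\Sing\Pi(R)\to\Sing\cc G_\Lambda(R)$. A simplex of the target which is trivial at a vertex lies in the image, as one sees by contracting $\Delta^i$ linearly to that vertex. So the homomorphism is surjective on Moore complexes in positive degrees, and hence is a Kan fibration. The quotient map $\Sing\cc G_\Lambda(R)\to\Sing Y_\Lambda(R)$ is a Kan fibration too. It follows that
$$\bb A^1\times\Pi\times\cc U_\Lambda\to Y_\Lambda,\qquad(\mu,z,u)\mapsto z(1)g(\mu)uo,$$
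becomes a Kan fibration with contractible source after applying $\Sing$. The same holds for its restrictions to $\mu=0$ and $\mu=1$. The pull-backs of $X$ along these three maps are $W^{[g]}$, $W^{g(0)}$ and $W^{g(1)}$. This proves the last two assertions. The first one follows from the case $g=1$, Proposition~\ref{model} and Lemma~\ref{normal}(1).
\end{proof}

\section{Gluing maps}

The aim of this section is to prove Theorem~\ref{gluing}. Let $\eps=\gamma_\eps h_\eps$ be a gluing datum over $k$. Let $d$ bound the degrees in $y$ of the entries of $\eps^{\pm1}$. Since $h_\eps$ preserves the big cell, there is an isomorphism
$$\theta_\eps:W^\eps\to W,\qquad(\phi,z)\mapsto(\gamma_\eps^{-1}\phi,\ \gamma_\eps^{-1}zh_\eps^{-1}),$$
and it takes $N^\eps$ to $N$.

\begin{constr}\label{sigma}
By Lemma~\ref{normal}(3), for $j>2d$ we have a map
\begin{equation}\label{glue}
N_j\to M,\qquad\phi\mapsto pr(\gamma_\eps^{-1}\phi).
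\end{equation}
If $j$ is large, then $\gamma_\eps^{-1}\cc U_j(A[x])\gamma_\eps\subset\cc U(A[x])$. So~\eqref{glue} descends to a map $\sigma_\eps:M\to M$, which does not depend on the large integer $j$. Since the inclusions between the $N_j$ are equivalences, \eqref{glue} is homotopic to $\sigma_\eps\circ pr$ for \emph{every} $j>2d$.
\end{constr}

For a gluing datum $\eps(\nu)$ over $k[\nu]$ the same construction gives an $\bb A^1$-homotopy from $\sigma_{\eps(0)}$ to $\sigma_{\eps(1)}$. Two factorizations of the same $\eps\in\cc K^1_k$ differ by an element of $\cc P^-(k[x])$, which can be joined to $1$. Thus the homotopy class of $\sigma_\eps$ does not depend on the factorization.

\begin{proof}[Proof of Theorem~\ref{gluing}]
For $\kappa\in\cc K^r_A$ let $\kappa_\mu\in\cc K^r_{A[\mu]}$ be obtained by the substitution $t\mapsto\mu t$. Then $\kappa_0=1$ and $\kappa_1=\kappa$. Using Lemma~\ref{paths}, define $\tau_\eps$ as the composite equivalence
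$$W\subset W^{[\eps_\mu]}\supset W^\eps\xrightarrow{\ \theta_\eps\ }W.$$
By Lemma~\ref{normal}(3), for $j>2d$ the constant paths give a map $\bb A^1\times N_j\to W^{[\eps_\mu]}$, $(\mu,\phi)\mapsto(\mu,\phi,\eps_\mu)$. It shows that $\tau_\eps\iota\simeq\iota\sigma_\eps$.

It remains to check that $\tau_\eps$ is homotopic to a translation. Choose paths $\gamma(\nu)\in\cc G(k[\nu][x])$ from $1$ to $\gamma_\eps$ and $h(\nu)\in\cc P^-(\Lambda_{k[\nu]})$ from $1$ to $h_\eps$. Then $g(\nu)=\gamma(\nu)^{-1}\eps h(\nu)^{-1}$ joins $\eps$ to $1$. The homotopy
$$\bb A^1\times W^\eps\to W^{[g]},\qquad(\nu,\phi,z)\mapsto(\nu,\ \gamma(\nu)^{-1}\phi,\ \gamma(\nu)^{-1}zh(\nu)^{-1}),$$
shows that $\theta_\eps$ is the transport along $g(\nu)o$. Hence $\tau_\eps$ is the transport along a loop in $\Sing Y_\Lambda(k)$. For a map of loop spaces, transport of the fibre along a loop in the base is multiplication by the image of that loop in the fibre. Proposition~\ref{model} completes the proof.
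\end{proof}

\section{Homotopies between gluing maps}

In this section we produce admissible gluing data and prove Theorem~\ref{cofinal}.

\begin{lem}\label{local}
Let $\eps\in\cc K^1_{k[\nu]}$. Suppose that $\Spec k[\nu,x]$ is covered by non-empty affine open subsets $\Spec C_i$, and that there are $\gamma_i\in\cc G(C_i)$ with $\gamma_i^{-1}\eps\in\cc P^-(k(\nu,x))$. Then $\eps$ underlies a gluing datum over $k[\nu]$. In particular, $\sigma_{\eps(0)}\simeq\sigma_{\eps(1)}$.
\end{lem}

\begin{proof}
The elements $\gamma_i^{-1}\gamma_j$ are polynomial in $s$, so they form a Zariski cocycle on $\Spec k[\nu,x,s]$. It is a coboundary by (F1). After multiplication on the right by elements of $\cc P^-(C_i)$, the $\gamma_i$ therefore glue to some $\gamma\in\cc G(k[\nu,x])$. The element $\gamma^{-1}\eps\in\cc G(\Lambda_{k[\nu]})$ is polynomial in $s$, as required.
\end{proof}

\begin{lem}\label{lower}
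Let $\alpha$ be a long root, let $m\geq1$ and let $f\neq0$ be a pointed rational function over $k$. Then $x_\alpha(fy^m)$ underlies an admissible gluing datum.
\end{lem}

\begin{proof}
Every element of $G(k)$ is joined to $1$ in $G(k[\nu])$. So conjugating a gluing datum $\eps$ by $G(k)$ does not change the homotopy class of $\sigma_\eps$. Replacing $f$ by $\pm f$, we may thus assume that $\alpha=\alpha_0$. Set $w=1/f$ and
$$S_1=\sum_{j=0}^{m-1}\nu^jw^{-j-1}s^{j-m},\qquad S_2=\sum_{j=0}^{m-1}\nu^{m-1-j}w^{-j-1}s^{j-m}.$$
Then $S_1(0)=fy^m$, $S_1(1)=S_2(1)$ and $S_2(0)=f^my$. It suffices to check that the elements $x_\alpha(S_1),x_\alpha(S_2)\in\cc K^1_{k[\nu]}$ satisfy the condition of Lemma~\ref{local}. On the open set where $f$ is regular we take the elements themselves. On the open set where $w$ is regular we use the identities
$$\mat{w-\nu s}{-y^m}{s^m}{0}\mat{1}{S_1}{0}{1}=\mat{w-\nu s}{-\nu^mw^{-m}}{s^m}{s^mS_1},$$
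$$\mat{\nu w-s}{-\nu^my^m}{w^m}{-w^mS_2}\mat{1}{S_2}{0}{1}=\mat{\nu w-s}{-w^{-m}}{w^m}{0}.$$
In each of them the first matrix lies in $SL_2(k[\nu,w,y^{\pm1}])$, and the right hand side is polynomial in $s$.
\end{proof}

\begin{lem}\label{conj}
For every $h\in\cc P^-(k(x))$ there is a monic $\delta\in k[x]$ with the following properties.
\begin{itemize}
\item[(1)] $hx_\beta(\delta w)h^{-1}\in\cc G(C[x])$ for all roots $\beta$, all $k$-algebras $C$ and all $w\in C[x,y^{\pm1}]$.
\item[(2)] If $\alpha$ is a long root, $m\geq1$, and $P\in k[x]$ is monic, prime to $\delta$ and of sufficiently large degree, then $hx_\alpha(\delta P^{-1}y^m)h^{-1}$ underlies an admissible gluing datum.
\end{itemize}
\end{lem}

\begin{proof}
Join $1$ to $h$ by a path $h(\nu)\in\cc P^-(k(x)[\nu])$. Choose a monic $\delta_0\in k[x]$ such that the entries of $\delta_0h(\nu)^{\pm1}$ are polynomial in $x$, and set $\delta=\delta_0^2$. The entries of $x_\beta(\delta w)-1$ are divisible by $\delta$, whence (1). For the same reason,
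$$\eps(\nu)=h(\nu)x_\alpha(\delta P^{-1}y^m)h(\nu)^{-1}$$
lies in $\cc G(k[\nu,x,P^{-1}])$. It lies in $\cc K^1_{k[\nu]}$ if $\deg P$ is large. Let $\gamma\in\cc G(k[x])$ be the first factor of the gluing datum $\eps(0)$ of Lemma~\ref{lower}. Now apply Lemma~\ref{local}, using $\eps(\nu)$ on $\{P\neq0\}$ and $h(\nu)\gamma$ on $\{\delta\neq0\}$.
\end{proof}

The matrices $\gamma_f$ are closed under multiplication:
$$\gamma_f\gamma_g=\gamma_{f\oplus g}.$$
This is Cazanave's sum of the rational functions $1/f$ and $1/g$. Indeed, setting $y=1$ in $\gamma_f$ and exchanging the two basis vectors gives the matrix by which he defines the sum.

\begin{lem}\label{compose}
For pointed rational functions $f,g$ over $k$ one has $\sigma_g\sigma_f\simeq\sigma_{f\oplus g}$.
\end{lem}

\begin{proof}
Write $\alpha=\alpha_0$. Let $\ell:\cc U(B)\to B$ be the homomorphism given by the $(-\alpha)$-component of $\cc U(B)/\cc U_2(B)=\mathrm{Lie}(G)\otimes B$. Let $N'(A)$ consist of those $uo\in N(A)$ for which $\ell(u)\in tO_A$. By~\eqref{split}, $M(A)$ is the quotient of $N'(A)$ by the kernel of $\ell$ on $\cc U(A[x])$. This kernel is contractible, so the inclusions $N_j\subset N'$, $j\geq2$, are equivalences.

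\emph{We claim that $N'\subset N^\eps$ for $\eps=x_\alpha(gy)$.} Let $uo\in N'(A)$ and write $u=u''x_{-\alpha}(\ell(u)s)$, so that $\ell(u'')=0$. The element $\eps^{-1}x_{-\alpha}(\ell(u)s)$ lies in $\cc K^1_A$. By Lemma~\ref{open}(2) it suffices to show that $\eps^{-1}u''\eps\in\cc P^-(\Lambda_A)$. For this it is enough to check that it lies in $G(\Lambda_A[[s]])$.

In the latter group $u''$ is a product of a torus element congruent to $1$ modulo $s$ and of elements $x_\beta(a_\beta)$, where $s$ divides each $a_\beta$ and $s^2$ divides $a_{-\alpha}$. Conjugation by $\eps$ multiplies the torus element by some $x_\alpha(a)$ with $a\in\Lambda_A[[s]]$, and it fixes $x_\alpha(a_\alpha)$. For $\beta\neq\pm\alpha$ it produces root elements whose parameters are multiples of $y^pa_\beta^q$, where $p\alpha+q\beta$ is a root and $q\geq1$. Since $\alpha$ is long, the triangle inequality gives $p\leq q$. Finally,
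$$\eps^{-1}x_{-\alpha}(a)\eps=\mat{1-agy}{-ag^2y^2}{a}{1+agy}$$
has no pole in $s$ when $s^2$ divides $a$. The claim follows. As $N_j\subset N'$ is an equivalence, the map $pr\circ\gamma_g^{-1}:N'\to M$ is homotopic to $\sigma_g\circ pr$.

\emph{We claim next that $\gamma_f^{-1}N_j\subset N'$ for large $j$.} Let $\phi=u''u'o$ be as in Lemma~\ref{normal}(2). By Lemma~\ref{open}(2), $x_\alpha(-fy)u'o=u_1o$ with $u_1\in\cc U(O_A)\cap\cc K^1_A$. Hence
$$\gamma_f^{-1}\phi=(\gamma_f^{-1}u''\gamma_f)\,h_fu_1o.$$
The first factor lies in $\cc U_2(\Lambda_A)$ for large $j$. In the notation of~\eqref{factor} one has $h_f=x_{-\alpha}(sV/P)\alpha^\vee(P)$. So the value of $\ell$ at $\gamma_f^{-1}\phi$ is $V/P+P^{-2}\ell(u_1)$, which lies in $tO_A$.

On $N_j$ we now get $\sigma_{f\oplus g}\circ pr=pr\circ\gamma_g^{-1}\gamma_f^{-1}\simeq\sigma_g\circ pr\circ\gamma_f^{-1}=\sigma_g\sigma_f\circ pr$.
\end{proof}

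\begin{proof}[Proof of Theorem~\ref{cofinal}]
By Lemma~\ref{compose}, $\sigma_{\eps_l}\cdots\sigma_{\eps_1}\simeq\sigma_f$ for a pointed rational function $f$, say of degree $n$. By~\eqref{factor} over $k[\nu]$, the homotopy class of $\sigma_f$ depends only on the naive homotopy class of $f$.

By Cazanave's theorem~\cite[Section 3]{Ca}, the B\'ezout form and its determinant identify the monoid of naive homotopy classes with the monoid of pairs $(b,d)$. Here $b$ is a stable isomorphism class of non-degenerate symmetric bilinear forms over $k$, and $d\in k^\times$ represents $\det b$ modulo squares. The function $t^2$ corresponds to $(\bb H,-1)$, where $\bb H$ is the hyperbolic plane, and so does $t\oplus(-t)$.

Let $f$ correspond to $(b,d)$, and choose $g$ corresponding to $(-b,(-1)^nd^{-1})$. Then $f\oplus g$ is homotopic to the sum of $n$ copies of $t^2$. Hence $\sigma_g\sigma_f\simeq(\sigma_{t^2})^n$, which settles the symplectic case. In the other cases $\alpha_0$ lies in a subsystem of type $A_2$, so some $k$-point of the torus conjugates $x_{\alpha_0}(ty)$ to $x_{\alpha_0}(-ty)$. Thus $\sigma_{t^2}\simeq\sigma_{-t}\sigma_t\simeq(\sigma_t)^2$.
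\end{proof}

\section{Reducing Theorem~\ref{lifting} to Proposition~\ref{approx}}

The following proposition removes one root element from a path. It is proved in the next section.

\begin{prop}\label{approx}
Let $C$ be a commutative $k$-algebra and let $\pi\in C$. Let
$$z=hx_\beta(a)h^{-1}z',$$
where $\beta$ is a good root, $a\in\pi\Lambda_C[y^{\pm1}]$, $h\in\cc P^-(k(x))$ and $z'\in\cc G(\Lambda_C)$. Then there is an integer $d$ such that for every $r\geq1$ there are an admissible gluing datum $\eps\in\cc K^r_k$ and elements $\kappa\in\cc K^r_C$, $\gamma\in\cc G(C[x])$, $v\in\cc U(\Lambda_C)$ with the following properties:
\begin{itemize}
\item[(a)] the entries of $\eps^{\pm1}$ have degree at most $d$ in $y$;
\item[(b)] $(\kappa,\gamma,v)\equiv(\eps,1,1)$ modulo $\pi$;
\item[(c)] $\kappa z=\gamma\,\eps\,z'v$.
\end{itemize}
\end{prop}

\begin{proof}[Reducing Theorem~\ref{lifting} to Proposition~\ref{approx}]
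By Lemma~\ref{paths} and simplicial approximation, after subdividing $K$ we may represent $a$ and $b$ by a simplicial map of pairs
$$F=(\phi,z):(K,L)\to(\Sing W(R),\Sing N(R)).$$
Attach the collar $L\times\Delta^1$ to $K$ along $L\times\{1\}$, extend $F$ constantly over it, and replace $L$ by $L\times\{0\}$. Let $A$ be the ring of simplicial maps $K\to R[\Delta^\bullet]$. Every $i$-simplex of $K$ gives a homomorphism $A\to R[\Delta^i]$. The coordinate of the collar, extended by $1$, is an element $\rho\in A$. It vanishes on $L$, and on each simplex either $\rho=1$ or $z=1$.

We first write $z$ as a word. Embed $K$ in a simplex $\Delta^p$. The simplicial group $\Sing\Pi(R)$ from the proof of Lemma~\ref{paths} is a contractible Kan complex, so $z$ extends to $\Delta^p$. Apply Corollary~\ref{word} to this extension and to the smooth algebra $R[\Delta^p]$. The homotopy of pairs $(\phi,z((1-\nu)\lambda+\nu\lambda^n))$ allows us to replace $z(\lambda)$ by $z(\lambda^n)$. The further substitution $\lambda\mapsto\rho\lambda$ does not change $F$. So we may assume that $z$ is induced by an element
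\begin{equation}\label{length}
z=h\,x_{\beta_1}(a_1)\cdots x_{\beta_l}(a_l)\,h^{-1},\qquad a_i\in\rho\lambda\,\Lambda_{A[\lambda]}[y^{\pm1}],\quad h\in\cc P^-(k(x)),
\end{equation}
with good roots $\beta_i$. (At this point $h=1$.) If $l=0$, then $F$ takes values in $\Sing N(R)$, and we set $a'=pr\circ F$. By induction it remains to prove the following

\medskip\noindent\emph{Claim. If $l>0$, then there are an admissible $\eps$ and a map of pairs $F'$ of the form~\eqref{length} with $l-1$ root elements such that $F'\simeq\tau_\eps F$ and $pr\circ F'|_L\simeq\sigma_\eps\circ pr\circ F|_L$.}
\medskip

Set $z'=h\,x_{\beta_2}(a_2)\cdots x_{\beta_l}(a_l)\,h^{-1}$. Let $d$ be given by Proposition~\ref{approx} for $C=A[\lambda]$ and $\pi=\rho\lambda$, and fix $j>2d$. Since $N_j\subset N$ is an equivalence, there is a homotopy $H$ in $|\Sing N(R)|$ from $\phi|_L$ to a map into $|\Sing N_j(R)|$. The images of $F$ and $H$ are contained in finite simplicial subsets. By Lemma~\ref{open}(3) we can therefore choose $r$ with two properties. Firstly, $H$ takes values in $|\Sing N^\eps(R)|$ for every $\eps\in\cc K^r_k$. Secondly, on each simplex of $K$ one has $\phi\in N^{\kappa z(1)}$ for every $\kappa\in\cc K^r$, over any extension of the ring of that simplex. Take $\eps,\kappa,\gamma,v$ as in Proposition~\ref{approx} for this $r$.

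By the second property and (b), the triple $(\mu,\phi,\kappa_\mu z)$ is a homotopy in $W^{[\eps_\mu]}$. By (c), it joins $F$ to the map $(\phi,\gamma\eps z'v)$ with values in $W^\eps$. Next consider
$$\bigl(\gamma(\nu)^{-1}\phi,\ \ \gamma(\nu\lambda)^{-1}\gamma(\lambda)\,\eps\,z'(\lambda)\,v((1-\nu)\lambda)\bigr).$$
Its first component lies in $X$, because $\gamma$ is polynomial in $x$. Its second component equals $\eps$ at $\lambda=0$. The condition at $\lambda=1$ holds because $v$ preserves the big cell. So this is a homotopy in $W^\eps$, and it ends at $(\gamma(1)^{-1}\phi,\eps z')$. Applying $\theta_\eps$, we find that $\tau_\eps F$ is homotopic to
$$F'=(\gamma_\eps^{-1}\gamma(1)^{-1}\phi,\ h_\eps z'h_\eps^{-1}).$$
This map has the form~\eqref{length} with $l-1$ root elements and with $h_\eps h$ in place of $h$.

On $L$ we have $\rho=0$, so that $\gamma=1$, $z'=1$ and $F'|_L=\gamma_\eps^{-1}\phi|_L$. By the first property of $r$, $\gamma_\eps^{-1}H$ is a homotopy in $|\Sing N(R)|$. Together with (a) and the last sentence of Construction~\ref{sigma}, it shows that $pr\circ F'|_L\simeq\sigma_\eps\circ pr\circ F|_L$. This proves the claim.
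\end{proof}

\section{Construction of $\eps$, $\kappa$, $\gamma$ and $v$ from Proposition~\ref{approx}}

Let $\beta$ be a good root and choose a long root $\alpha\neq\beta$ with $(\alpha,\beta)>0$. Then $\beta-\alpha$ is a root. Let $\beta'=\beta-i\alpha$, $i\geq1$, be the lowest root of the $\alpha$-string through $\beta$.

\begin{lem}\label{identity}
Let $a$ and $u$ be variables. For a suitable sign there is an identity
$$\xi(a,u)\,x_\beta(a)=x_{\beta'}(\pm au^{-i})\,x_\alpha(u)\,\omega(a,u).$$
Here $\xi\in G(k[a,u])$ is trivial modulo $u$, and $\omega\in G(k[a,u^{-1}])$ is trivial modulo $au^{-1}$.
\end{lem}

\begin{proof}
Order the roots $p\alpha+q\beta'$ with $p\geq0$, $q\geq1$ as follows. Put first those with $p>iq$, then $\beta$, and then those with $p<iq$. Note that $\beta$ is the only one with $p=iq$. For this order the Chevalley commutator formula reads
$$x_\alpha(-u)x_{\beta'}(b)x_\alpha(u)=\prod x_{p\alpha+q\beta'}(c_{pq}u^pb^q),\qquad c_{pq}\in\bb Z.$$
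The constants $c_{p1}$ are those of the adjoint action of $x_\alpha(-u)$ on the root vector of $\beta'$. Since $\beta'-\alpha$ is not a root, $c_{i1}=\pm1$. Set $b=c_{i1}au^{-i}$. The parameters on the right become integer multiples of $a^qu^{p-iq}$. So the product has the form $\xi'x_\beta(a)\omega'$, where $\xi'\in G(k[a,u])$ is trivial modulo $u$ and $\omega'\in G(k[a,u^{-1}])$ is trivial modulo $au^{-1}$. Take $\xi=x_\alpha(u)\xi'$ and $\omega=(\omega')^{-1}$.
\end{proof}

We shall substitute for $u$ an element with a zero of high order at $x=\infty$ and a pole of high order at $y=\infty$. The zero puts $\xi$ in $\cc K^r$, and the pole puts $\omega$ in $\cc U$.

\begin{proof}[Proof of Proposition~\ref{approx}]
Let $\delta$ be attached to $h$ by Lemma~\ref{conj}. Let $m\geq1$ and let $P\in k[x]$ be monic and prime to $\delta$; both are specified below. Set
$$u=\delta P^{-1}y^m,$$
a unit of $\Lambda_k[y^{\pm1}]$. Let $w\in C[x,y^{\pm1}]$ be the first component of $\delta^{-1}u^{-i}a$ in the decomposition~\eqref{split}, taken coefficientwise in $y$. Set $a'=\delta u^iw$. Since~\eqref{split} is $C$-linear, $w$ and $a'$ are divisible by $\pi$. Only those powers of $y$ which occur in $a$ can occur in $a'$. Moreover,
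\begin{equation}\label{error}
a-a'\in t^{\,i\deg P-(i+1)\deg\delta}\,O_C[y^{\pm1}].
\end{equation}
With the sign from Lemma~\ref{identity}, define
\begin{align*}
\eps&=h\,x_\alpha(u)\,h^{-1},&\kappa&=h\,\xi(a',u)\,x_\beta(a'-a)\,h^{-1},\\
\gamma&=h\,x_{\beta'}(\pm\delta w)\,h^{-1},&v&=(z')^{-1}h\,\omega(a',u)\,h^{-1}z'.
\end{align*}
As $a'u^{-i}=\delta w$, Lemma~\ref{identity} gives (c). Setting $a=0$ in that lemma gives $\xi(0,u)=x_\alpha(u)$, and (b) follows. By Lemma~\ref{conj}(1), $\gamma\in\cc G(C[x])$.

We now choose $m$. The entries of $\omega(a',u)-1$ are fixed polynomials in $a'$ and $u^{-1}$ which are divisible by $u^{-1}$. Hence the entries of $v-1$ have degree at most $m_0-m$ in $y$, where $m_0$ depends on $a$, $h$, $z'$, but not on $m$ or $P$. Fix $m>m_0$. Then $v\in\cc U(\Lambda_C)$. The degrees in $y$ of the entries of $\eps^{\pm1}$ are bounded by an integer $d$ which does not depend on $P$. This is (a).

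Finally let $r$ be given, and let $\deg P$ grow. By~\eqref{error}, the order in $t$ of $a-a'$ tends to infinity, so the order of the pole of $a'$ stays bounded. The order of $u$ tends to infinity too. The entries of $\xi(a',u)-1$ are fixed polynomials in $a'$ and $u$ which are divisible by $u$, and $h$ is fixed. Thus $\kappa\in\cc K^r_C$ and $\eps\in\cc K^r_k$ for large $\deg P$. By Lemma~\ref{conj}(2), $\eps$ is admissible for large $\deg P$.
\end{proof}

This completes the proof of Theorem~\ref{lifting}, and hence of Theorem~\ref{main}.

\section{Two applications}\label{appl}

Taking $\pi_0$ in Theorem~\ref{main} gives a description of motivic homotopy classes by algebraic families of bundles.

\begin{cor}
Let $R$ be a smooth $k$-algebra. Let $\overline M(R)$ be the quotient of $M(R)$ by the equivalence relation generated by families over $R[\lambda]$. Then there is a natural bijection
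$$\colim\bigl(\overline M(R)\xrightarrow{\sigma}\overline M(R)\xrightarrow{\sigma}\cdots\bigr)\cong[(\Spec R)_+\wedge\bb P^1\wedge\bb P^1,BG]_{\bb A^1}.$$
\end{cor}

Complex realization $\operatorname{Re}$ preserves homotopy colimits and finite products, but it does not preserve loop spaces in general.

\begin{cor}
Let $k=\bb C$ and $G=SL_r$ with $r\geq3$. Then the canonical map
$$\psi:\operatorname{Re}(\Omega^2_{\bb P^1}\mathbf B)\to\Omega^4BSL_r(\bb C)$$
is a weak equivalence.
\end{cor}

\begin{proof}
The map $\psi$ respects loop multiplication, so it takes $\tau$ to a translation. The composite $\psi\circ\operatorname{Re}(\iota)$ classifies the universal framed bundle. By~\cite{At,Do} its restriction to $M_n(\bb C)$ is the Atiyah--Jones map into the component of charge $n$. It follows that $\sigma$ raises the charge by a constant. The constant is positive, because $\sigma$ takes the trivial bundle to a bundle which is non-trivial on the line $\{x=0\}$.

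By Theorem~\ref{main}, $\operatorname{Re}(\mathbf Z)$ is the mapping telescope of $\sigma$ on $\coprod_nM_n(\bb C)$. On the $j$-th term of the telescope, $\psi$ is the Atiyah--Jones map followed by a translation. By~\cite{Ti}, the connectivity of the Atiyah--Jones map tends to infinity with the charge. Hence $\psi$ is bijective on $\pi_0$ and on all homotopy groups.
\end{proof}

\end{document}
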